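\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Trd}{\mathrm{Trd}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\begin{document}

\title{Division algebras of degree $8$ over surfaces are cyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every central division algebra of degree $8$ over the function field of a surface over an algebraically closed field is cyclic, and that every one of degree $16$ is an abelian crossed product. Both statements hold over any $C_2$ field containing the eighth roots of unity. It follows that the cyclicity conjecture for surfaces holds for all periods dividing $120$.
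\end{abstract}
\maketitle

\section*{Introduction}

A central division algebra of degree $n$ over a field $F$ is a \textit{crossed product} if it contains a Galois extension of $F$ of degree $n$. It is \textit{cyclic} if the Galois group can be taken to be $\Z/n$. When $F$ contains a primitive $n$th root of unity $\zeta$, the cyclic algebras are the symbol algebras $(a,b)_n$, generated by $x$ and $y$ subject to
$$x^n=a,\qquad y^n=b,\qquad yx=\zeta xy.$$

Division algebras need not have such a presentation. Amitsur \cite{Amitsur} constructed some of degree $8$ that are not even crossed products. The situation is expected to be better over fields of small dimension. This article deals with \textit{function fields of surfaces}, by which we always mean finitely generated fields of transcendence degree $2$ over an algebraically closed field.

\subsection{The cyclicity conjecture}

Say that a Brauer class of period $n$ is \textit{cyclic} if a cyclic extension of degree $n$ splits it. Equivalently, its index is $n$ and the division algebra representing it is cyclic.

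Over the function field of a surface, period and index coincide, by de Jong's theorem \cite{deJong} (see \cite[Theorem 4.2.2.3]{Lieblich} for arbitrary characteristic). A folklore conjecture, recorded for instance in \cite[\S 23]{HP}, predicts that every Brauer class over such a field is cyclic. Its strictly henselian local analogue is known for periods prime to the residue characteristic \cite[Theorem 2.1]{CTOP}.

The conjecture itself is known for few periods, even over $\C(x,y)$. Period $2$ follows from the equality of period and index, and so does period $3$, by Wedderburn's theorem that algebras of degree $3$ are cyclic (see also \cite{Artin}). In characteristic $\neq 2$, period $4$ follows from the cyclicity criterion of Rost, Serre and Tignol \cite{RST}. Period $5$ was settled very recently by Belmans and Van den Bergh \cite[Corollary C]{BVdB}. In characteristic $0$, these results together cover the periods dividing $60$.

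\subsection{Algebras of degree $8$ and $16$}

We settle the case of period $8$. Recall that a field is $C_2$ if every form of degree $d\geq 1$ in more than $d^2$ variables over it has a nontrivial zero. Function fields of surfaces are $C_2$, as are function fields of curves over arbitrary $C_1$ fields \cite{Lang, Nagata}.

\begin{thm}[Theorem \ref{th8}]
\label{intro8}
Let $F$ be a $C_2$ field over which $T^8-1$ splits. Every central division algebra of degree $8$ over $F$ is cyclic.
\end{thm}

In the next $2$-power degree, we obtain a weaker conclusion.

\begin{thm}[Theorem \ref{th16}]
\label{intro16}
Let $F$ be a $C_2$ field over which $T^8-1$ splits. Every central division algebra of degree $16$ over $F$ is a crossed product with abelian Galois group.
\end{thm}

In particular, Amitsur's phenomenon does not occur in degrees $8$ and $16$ over these fields.

\subsection{Consequences for surfaces}

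Combining these theorems with the results recalled above and with Albert's theory of $p$-algebras yields the following statement.

\begin{thm}[Theorem \ref{thsurf}]
\label{introsurf}
Let $F$ be the function field of a surface and let $\alpha\in\Br(F)$ have period $n$. If $F$ has characteristic $p\in\{2,3,5\}$, let $n'$ be the prime-to-$p$ part of $n$. Otherwise, set $n':=n$.
\begin{enumerate}[(i)]
\item If $n'$ divides $120$, then $\alpha$ is cyclic.
\item If $n'$ divides $240$, then $\alpha$ is split by an abelian extension of degree $n$.
\end{enumerate}
\end{thm}

We do not prove the conjecture for all periods. In characteristic $0$, the smallest periods that remain open are $7$ and $9$, and the smallest power of $2$ is $16$.

For arbitrary powers of $2$, we get a bound on the number of symbols. Matzri \cite{Matzri} proved that a class killed by $2^r$ over a $C_2$ field with enough roots of unity is a sum of $r$ symbols. The case of period $4$ lowers this to $\lceil r/2\rceil$, and Theorem \ref{intro8} lowers it further.

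\begin{cor}[Corollary \ref{corlength}]
Let $F$ be a $C_2$ field containing a primitive $2^r$th root of unity. Every class in $\Br(F)[2^r]$ is a sum of at most $\lceil r/3\rceil$ classes of symbol algebras of degree $2^r$.
\end{cor}

\subsection{Proof of the main theorem}

Assume that the characteristic is not $2$, and let $D$ be a division algebra of degree $8$ as in Theorem \ref{intro8}. The cyclicity of $2[D]$ provides an element $\theta\in D$ of degree $4$ with $\theta^4\in F$. The elements $z\in D$ with $z\theta=\sqrt{-1}\,\theta z$ form a vector space of dimension $16$, and the fourth power of each of them has degree at most $2$ over $F$. If $z\neq 0$ and $z^4$ has reduced trace zero, then $z^8\in F$ and $D$ is cyclic.

This is a quartic equation in $16$ variables, one variable too few for the $C_2$ property. We gain the missing variable from the identity $(z+t\theta)^4=z^4+t^4\theta^4$ for $t\in F$. It shows that the fourth power of $z+t\theta$ still has degree at most $2$.

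Two ingredients of this argument are classical. Building subfields from powers of elements that normalize a cyclic subfield is a standard device, used for instance by Rowen and Saltman \cite{RS} in degree $p^2$. The displayed identity underlies the theory of Kummer spaces, which Matzri \cite{Matzri} combined with the $C_i$ property to shorten sums of symbols. He works with spaces of elements whose powers are central, and looks for nilpotent elements. We work inside a division algebra, with elements whose powers are only quadratic, and apply the $C_2$ property to a trace.

\subsection{Structure of the article}

Section \ref{secC2} collects known facts about Brauer groups and $C_2$ fields. Section \ref{sechalf} contains the main argument, carried out over an arbitrary field. Periods that are powers of the characteristic are treated in Section \ref{secp}. The theorems above are deduced in Section \ref{secappli}.

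\section{Brauer groups of $C_2$ fields}
\label{secC2}

\subsection{Generalities on division algebras}
\label{pargen}

Let $D$ be a central division algebra of degree $n$ over a field $F$, with class $\alpha\in\Br(F)$, so that $\ind(\alpha)=n$. We use the following standard facts (see \cite[Chapters 12--16]{Pierce}).

The period $\per(\alpha)$ divides $n$ and has the same prime factors. If $L/F$ is finite, then $n$ divides $[L:F]\cdot\ind(\alpha_L)$. The class $\alpha$ has a splitting field of degree $n$, and an extension of degree $n$ splits $\alpha$ if and only if it embeds in $D$. If $L\subset D$ is a subfield containing $F$, then $[L:F]$ divides $n$, and the centralizer of $L$ in $D$ has dimension $n^2/[L:F]$ over $F$. Finally, the reduced trace of $x\in D$ is
\begin{equation}
\label{trace}
\Trd(x)=\frac{n}{[F(x):F]}\,\Tr_{F(x)/F}(x).
\end{equation}

\subsection{Classes of $2$-power period}

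Finite extensions of $C_2$ fields are $C_2$, by the Lang--Nagata theorem \cite{Lang, Nagata}. The next lemma is well known (compare \cite{Artin}), and we recall its proof.

\begin{lem}
\label{lemperind}
Let $F$ be a $C_2$ field. If the period of $\alpha\in\Br(F)$ is a power of $2$, then $\ind(\alpha)=\per(\alpha)$.
\end{lem}

\begin{proof}
Let $Q_1$ and $Q_2$ be quaternion division algebras over $F$. The pairs $(x_1,x_2)\in Q_1\times Q_2$ with equal reduced traces form a vector space of dimension $7$. The difference of the reduced norms descends to a quadratic form on its quotient by $F\cdot(1,1)$. This form has $6$ variables, so it has a nontrivial zero.

We get a pair $(x_1,x_2)\notin F\cdot(1,1)$ whose entries have the same reduced characteristic polynomial. If one entry were a scalar $\lambda$, the other would be a root of $(T-\lambda)^2$ in a division algebra, hence also equal to $\lambda$. So $F(x_1)\simeq F(x_2)$ is a quadratic extension splitting both $Q_1$ and $Q_2$. Consequently, $[Q_1]+[Q_2]$ is the class of a quaternion algebra.

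Quaternion algebras generate $\Br(F)[2]$, by Merkurjev's theorem \cite{Merkurjev} in characteristic $\neq 2$ and by \cite[Theorem 9.1.4]{GS} in characteristic $2$. The lemma follows when $\per(\alpha)\leq 2$.

If $\per(\alpha)=2^r$ with $r\geq 2$, then $2^{r-1}\alpha$ is split by a quadratic extension $L$, which is again $C_2$. By induction, $\ind(\alpha_L)$ divides $2^{r-1}$. Hence $\ind(\alpha)$ divides $2^r$.
\end{proof}

\begin{lem}
\label{lemembed}
Let $D$ be a central division algebra of degree $2m$ over a $C_2$ field $F$, where $m$ is a power of $2$. Then $2[D]$ has period and index $m$, and every extension $L/F$ of degree $m$ that splits $2[D]$ embeds in $D$.
\end{lem}

\begin{proof}
The first assertion follows from Lemma \ref{lemperind}, applied to $[D]$ and to $2[D]$. The class $[D]_L$ is killed by $2$. By Lemma \ref{lemperind} applied over $L$, it is split by an extension $M/L$ of degree at most $2$. As $2m$ divides $[M:F]$, we have $[M:F]=2m$. So $M$ embeds in $D$, and so does $L$.
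\end{proof}

\section{Algebras with a cyclic subfield of half degree}
\label{sechalf}

Throughout this section, $m\geq 2$ is a power of $2$, and $F$ is a field of characteristic $\neq 2$ containing a primitive $m$th root of unity $\zeta$. We do not assume that $F$ is $C_2$. We fix a central division algebra $D$ of degree $2m$ over $F$, and a subfield $L\subset D$ that is cyclic of degree $m$ over $F$.

\subsection{Elements with quadratic $m$th power}

By Kummer theory, $L=F(\theta)$ for some $\theta$ such that $a:=\theta^m$ belongs to $F^*$. Consider the $F$-vector spaces
$$W:=\{z\in D\mid z\theta=\zeta\theta z\}\quad\textrm{and}\quad V:=W+F\theta.$$

\begin{lem}
\label{lemdim}
One has $\dim_F W=4m$ and $\dim_F V=4m+1$.
\end{lem}

\begin{proof}
By the Skolem--Noether theorem, the automorphism $\theta\mapsto\zeta\theta$ of $L$ is conjugation by some $j\in D^*$. An element $z\in D$ lies in $W$ exactly when $zj^{-1}$ commutes with $\theta$. So $W=Cj$, where $C$ is the centralizer of $L$. It follows that $\dim_F W=(2m)^2/m=4m$. As $\zeta\neq 1$, we have $\theta\notin W$.
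\end{proof}

\begin{lem}
\label{lemW}
Let $z\in W$ be nonzero and set $u:=z^m$. Then $u$ commutes with $L$, one has $[F(u):F]\leq 2$, and $F(u)\cap L=F$.
\end{lem}

\begin{proof}
We have $u\theta=\zeta^m\theta u=\theta u$. So $M:=F(\theta,u)$ is a subfield of $D$, and $[M:F]\leq 2m$. Conjugation by $z$ sends $\theta$ to $\zeta\theta$ and fixes $u$. It therefore induces an $F$-automorphism $\sigma$ of $M$, of order exactly $m$. By Artin's lemma, $[M:M^{\sigma}]=m$, so that $[M^{\sigma}:F]\leq 2$. To conclude, note that $F(u)\subset M^{\sigma}$ and that $M^{\sigma}\cap L=F$.
\end{proof}

\begin{prop}
\label{propV}
For all $w\in V$, one has $[F(w^m):F]\leq 2$.
\end{prop}

\begin{proof}
Write $w=z+t\theta$ with $z\in W$ and $t\in F$. Since $z(t\theta)=\zeta(t\theta)z$, the $q$-binomial formula gives
$$w^m=\sum_{i=0}^m\binom{m}{i}_{\!\zeta}(t\theta)^{m-i}z^i.$$
The two extreme coefficients are equal to $1$. For $0<i<m$, one has
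$$\binom{m}{i}_{\!\zeta}=\frac{(1-\zeta^m)(1-\zeta^{m-1})\cdots(1-\zeta^{m-i+1})}{(1-\zeta)(1-\zeta^2)\cdots(1-\zeta^i)}=0.$$
Hence $w^m=z^m+at^m$ belongs to $F(z^m)$. This field has degree at most $2$ over $F$, by Lemma \ref{lemW} if $z\neq 0$ and trivially if $z=0$.
\end{proof}

\subsection{Galois maximal subfields}

The first of the next two propositions uses only $W$, and belongs to the same circle of ideas as \cite{RS}.

\begin{prop}
\label{propcrossed}
The algebra $D$ contains a Galois extension of $F$ with group $\Z/m\times\Z/2$.
\end{prop}

\begin{proof}
It suffices to find a quadratic extension $E\subset D$ of $F$ that commutes with $L$ and satisfies $E\cap L=F$, as the compositum $LE$ then has the required group. Choose a nonzero $z\in W$. If $z^m\notin F$, Lemma \ref{lemW} allows us to take $E:=F(z^m)$.

Suppose that $z^m\in F$. The subalgebra $B\subset D$ generated by $\theta$ and $z$ is a nonzero quotient of the symbol algebra $(a,z^m)_m$. It is therefore central simple of degree $m$. By the double centralizer theorem, $D=B\otimes_F Q$ for a quaternion division algebra $Q$. Let $E$ be a quadratic subfield of $Q$.
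\end{proof}

The map
\begin{equation}
\label{defPhi}
\Phi:V\to F,\qquad \Phi(w):=\Trd(w^m)
\end{equation}
is given, in any basis of $V$, by a form of degree $m$ in $4m+1$ variables with coefficients in $F$.

\begin{prop}
\label{propcyclic}
Let $w\in V$ be a nonzero element with $\Phi(w)=0$.
\begin{enumerate}[(i)]
\item The element $c:=w^{2m}$ belongs to $F$ and is not a square in $F$.
\item If $F$ contains a primitive $2m$th root of unity, then $F(w)$ is a cyclic extension of $F$ of degree $2m$. In particular, $D$ is cyclic.
\end{enumerate}
\end{prop}

\begin{proof}
Set $v:=w^m$. It is nonzero because $D$ is a division algebra. If $v$ were in $F$, we would have $\Phi(w)=2mv\neq 0$. So $F(v)$ is a quadratic extension of $F$, by Proposition \ref{propV}. By (\ref{trace}),
$$0=\Phi(w)=m\,\Tr_{F(v)/F}(v).$$
As $m$ is invertible in $F$, the minimal polynomial of $v$ over $F$ has no linear term. So $c=v^2$ belongs to $F$, and $T^2-c$ is irreducible. This proves (i).

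Under the hypothesis of (ii), Kummer theory shows that $F(w)/F$ is cyclic, of degree equal to the order of $c$ in $F^*/(F^*)^{2m}$. If this order were not $2m$, it would divide $m$. We could then write $c^m=s^{2m}$ with $s\in F^*$, and $c/s^2$ would be an $m$th root of unity. All $m$th roots of unity are squares in $F$, so this contradicts (i).
\end{proof}

\section{Periods that are powers of the characteristic}
\label{secp}

Let $F$ be a field of characteristic $p>0$. We rely on two classical facts.
\begin{enumerate}[(a)]
\item A central division algebra of degree $p^r$ over $F$ is cyclic if and only if it is split by a simple purely inseparable extension of degree at most $p^r$ \cite[Chapter VII, Theorem 27]{Albert}.
\item The Frobenius endomorphism of $F$ induces multiplication by $p$ on $\Br(F)$ (see \cite[\S 4.1]{Jacobson}). Hence a class split by $F^{1/p^r}$ is killed by $p^r$.
\end{enumerate}
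The next proposition is an easy consequence of them, and may well be known to experts.

\begin{prop}
\label{propp}
Assume that all Brauer classes of period $p$ over all finite purely inseparable extensions of $F$ are cyclic. Then every class in $\Br(F)$ whose period is a power of $p$ is cyclic.
\end{prop}

\begin{proof}
We claim that a class $\alpha\in\Br(F)$ of period $p^r$ is split by a simple purely inseparable extension of degree $p^r$. This implies that $\ind(\alpha)=p^r$, and then that $\alpha$ is cyclic, by (a).

We argue by induction on $r$, the case $r=0$ being trivial. Let $F'/F$ be a purely inseparable extension of degree $p^{r-1}$ splitting $p\alpha$. The class $\alpha_{F'}$ is killed by $p$. By the hypothesis and (a), it is split by a purely inseparable extension $F''/F'$ of degree at most $p$.

Since $p^{r-1}\alpha\neq 0$, it follows from (b) that some $x\in F''$ satisfies $x^{p^{r-1}}\notin F$. Then $[F(x):F]\geq p^r\geq[F'':F]$. So $F''=F(x)$ has degree $p^r$, which proves the claim.
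\end{proof}

\section{Applications to the cyclicity conjecture}
\label{secappli}

\subsection{Division algebras over $C_2$ fields}

\begin{thm}
\label{th8}
Let $F$ be a $C_2$ field over which $T^8-1$ splits. Every central division algebra over $F$ of degree dividing $8$ is cyclic. If $F$ has characteristic $2$, the same holds in every $2$-power degree.
\end{thm}

\begin{proof}
Quaternion algebras are cyclic over every field. By Lemma \ref{lemperind}, classes of period $2$ are therefore cyclic over all finite extensions of $F$. In characteristic $2$, the theorem now follows from Proposition \ref{propp}.

Assume that the characteristic is not $2$, so that $F$ contains a primitive eighth root of unity. Let $D$ be a central division algebra of degree $2m$. We treat first $m=2$ and then $m=4$, so that in each case the theorem is already known in degree $m$.

By Lemma \ref{lemembed}, the class $2[D]$ has index $m$. It is thus split by a cyclic extension $L/F$ of degree $m$, which embeds in $D$ by the same lemma. We are now in the setting of Section \ref{sechalf}. The form $\Phi$ of (\ref{defPhi}) has degree $m$ and $4m+1$ variables. As $9>2^2$ and $17>4^2$, it has a nontrivial zero. Proposition \ref{propcyclic} (ii) shows that $D$ is cyclic.
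\end{proof}

\begin{thm}
\label{th16}
Let $F$ be a $C_2$ field over which $T^8-1$ splits, and let $D$ be a central division algebra of degree $16$ over $F$. Then $D$ contains an abelian extension of $F$ of degree $16$. Its group can be taken to be $\Z/16$ in characteristic $2$, and $\Z/8\times\Z/2$ otherwise.
\end{thm}

\begin{proof}
Characteristic $2$ is covered by Theorem \ref{th8}. In the other characteristics, Lemma \ref{lemembed} and Theorem \ref{th8} show that $2[D]$ is split by a cyclic extension of degree $8$, and that this extension embeds in $D$. Apply Proposition \ref{propcrossed} with $m=8$.
\end{proof}

\begin{rems}
(i) The argument does not prove cyclicity in degree $16$. There, $\Phi$ is a form of degree $8$ in $33$ variables, whereas the $C_2$ property requires $65$.

(ii) Let $F$ be a $C_2$ field of characteristic $\neq 2$ that is only assumed to contain $\sqrt{-1}$. The proof of Theorem \ref{th8}, with Proposition \ref{propcyclic} (i) in the last step, shows that a central division algebra of degree $8$ over $F$ contains a root of $T^8-c$ for some nonsquare $c\in F$. This polynomial is irreducible because $-4$ is a square in $F$. So the algebra still has a maximal subfield of the form $F(c^{1/8})$.
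\end{rems}

\subsection{Function fields of surfaces}

\begin{thm}
\label{thsurf}
Let $F$ be the function field of a surface and let $\alpha\in\Br(F)$ have period $n$. If $F$ has characteristic $p\in\{2,3,5\}$, let $n'$ be the prime-to-$p$ part of $n$. Otherwise, set $n':=n$.
\begin{enumerate}[(i)]
\item If $n'$ divides $120$, then $\alpha$ is cyclic.
\item If $n'$ divides $240$, then $\alpha$ is split by an abelian extension of degree $n$.
\end{enumerate}
\end{thm}

\begin{proof}
Every finite extension $F'$ of $F$ is the function field of a surface, so period and index coincide over $F'$ (see \cite{deJong} and \cite[Theorem 4.2.2.3]{Lieblich}). Over any field, central division algebras of degree $2$, $3$ or $5$ are cyclic. This is due to Wedderburn in degree $3$ (see \cite[\S 15.6]{Pierce}), and is \cite[Theorem A]{BVdB} in degree $5$. Hence all classes of period $2$, $3$ or $5$ over $F'$ are cyclic.

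A compositum of cyclic (resp.\ abelian) extensions of pairwise coprime degrees is cyclic (resp.\ abelian), and its degree is the product of theirs. Decomposing $\alpha$ into primary components, we may therefore assume that $n>1$ is a power of a prime $\ell$. Our hypotheses force $\ell\in\{2,3,5\}$.

If $\ell$ is the characteristic of $F$, then $\alpha$ is cyclic by Proposition \ref{propp}. Otherwise $n=n'$. The cases $n=3$ and $n=5$ were treated above. If $n$ divides $8$, apply Theorem \ref{th8}. The only remaining case is $n=16$, which occurs only in (ii) and follows from Theorem \ref{th16}.
\end{proof}

\subsection{Symbol length}

\begin{cor}
\label{corlength}
Let $F$ be a $C_2$ field containing a primitive $2^r$th root of unity, with $r\geq 1$. Every class in $\Br(F)[2^r]$ is a sum of at most $\lceil r/3\rceil$ classes of symbol algebras of degree $2^r$.
\end{cor}

\begin{proof}
Fix a primitive $2^r$th root of unity $\xi$. For $s\leq r$, use $\xi^{2^{r-s}}$ to define symbols of degree $2^s$. In $\Br(F)$, one then has
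\begin{equation}
\label{symbols}
(a,b)_{2^s}=2^{r-s}(a,b)_{2^r}=(a,b^{2^{r-s}})_{2^r}.
\end{equation}

Fix $\alpha\in\Br(F)[2^r]$. If $r\leq 3$, then $\alpha$ is cyclic by Lemma \ref{lemperind} and Theorem \ref{th8}, whose proof in degree $2^s$ uses only the $2^s$th roots of unity. By (\ref{symbols}), it is the class of one symbol algebra of degree $2^r$.

If $r>3$, the previous case shows that $2^{r-3}\alpha=(a,b)_8$ for some $a,b\in F^*$. By (\ref{symbols}), the class $\alpha-(a,b)_{2^r}$ is killed by $2^{r-3}$. By induction, it is a sum of at most $\lceil r/3\rceil-1$ symbols of degree $2^{r-3}$. Using (\ref{symbols}) to rewrite these in degree $2^r$ completes the proof.
\end{proof}

\begin{thebibliography}{BVdB26}

\bibitem[Alb39]{Albert}
A.~A. Albert, \emph{Structure of algebras}, Amer. Math. Soc. Colloq. Publ. 24, 1939.

\bibitem[Ami72]{Amitsur}
S.~A. Amitsur, \emph{On central division algebras}, Israel J. Math. \textbf{12} (1972), 408--420.

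\bibitem[Art82]{Artin}
M.~Artin, \emph{Brauer--Severi varieties}, Brauer groups in ring theory and algebraic geometry, Lecture Notes in Math. 917, Springer, 1982, 194--210.

\bibitem[BVdB26]{BVdB}
P.~Belmans and M.~Van den Bergh, \emph{Division algebras of degree $5$ are cyclic}, preprint 2026, arXiv:2612.05994.

\bibitem[CTOP02]{CTOP}
J.-L. Colliot-Th\'el\`ene, M.~Ojanguren and R.~Parimala, \emph{Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes}, Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002, 185--217.

\bibitem[dJ04]{deJong}
A.~J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. \textbf{123} (2004), 71--94.

\bibitem[GS06]{GS}
P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Stud. Adv. Math. 101, Cambridge Univ. Press, 2006.

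\bibitem[HP24]{HP}
J.~Hotchkiss and A.~Perry, \emph{The period-index conjecture for abelian threefolds and Donaldson--Thomas theory}, preprint 2024, arXiv:2405.03315.

\bibitem[Jac96]{Jacobson}
N.~Jacobson, \emph{Finite-dimensional division algebras over fields}, Springer, 1996.

\bibitem[Lan52]{Lang}
S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. (2) \textbf{55} (1952), 373--390.

\bibitem[Lie08]{Lieblich}
M.~Lieblich, \emph{Twisted sheaves and the period-index problem}, Compos. Math. \textbf{144} (2008), 1--31.

\bibitem[Mat16]{Matzri}
E.~Matzri, \emph{Symbol length in the Brauer group of a field}, Trans. Amer. Math. Soc. \textbf{368} (2016), 413--427.

\bibitem[Mer81]{Merkurjev}
A.~S. Merkurjev, \emph{On the norm residue symbol of degree $2$}, Dokl. Akad. Nauk SSSR \textbf{261} (1981), 542--547.

\bibitem[Nag57]{Nagata}
M.~Nagata, \emph{Note on a paper of Lang concerning quasi algebraic closure}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. \textbf{30} (1957), 237--241.

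\bibitem[Pie82]{Pierce}
R.~S. Pierce, \emph{Associative algebras}, Grad. Texts in Math. 88, Springer, 1982.

\bibitem[RS92]{RS}
L.~H. Rowen and D.~J. Saltman, \emph{Prime-to-$p$ extensions of division algebras}, Israel J. Math. \textbf{78} (1992), 197--207.

\bibitem[RST06]{RST}
M.~Rost, J.-P. Serre and J.-P. Tignol, \emph{La forme trace d'une alg\`ebre simple centrale de degr\'e $4$}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006), 83--87.

\end{thebibliography}

\end{document}
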